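\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cstar}{\ensuremath{\mathrm{C}^{*}}}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Failure of the dichotomy]{Failure of the dichotomy for ample groupoids and for \cstar-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
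Rainone and Sims proved that the reduced \cstar-algebra of a minimal, topologically
principal, ample groupoid is stably finite or purely infinite, provided that its type
semigroup is almost unperforated. We show that this dichotomy is false in general, even
for principal groupoids over the Cantor set, and we determine exactly which type
semigroups force it. By a related argument, every separable unital simple \cstar-algebra
embeds in one of real rank zero with no new subequivalences among its projections.
Consequently there is a simple \cstar-algebra of real rank zero containing both a non-zero
finite projection and an infinite projection.
\end{abstract}

\maketitle

\section{Introduction}

Ample groupoids supply a large stock of simple \cstar-algebras with many projections, and
the familiar ones are all either stably finite or purely infinite. For simple
\cstar-algebras at large, R{\o}rdam~\cite{Ro} showed that this dichotomy fails. His
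obstruction is an Euler class over an infinite product of spheres, and he asked whether
the dichotomy survives for algebras of real rank zero. One may ask the same about the
dynamical form of zero-dimensionality: if $G$ is minimal, topologically principal and
ample, must $\cstar_r(G)$ be stably finite or purely infinite? We answer both questions in
the negative.

The positive results on the second question go through the type semigroup $S(G)$, which
records equidecomposability of compact open sets. Extending work of R{\o}rdam and
Sierakowski~\cite{RoS}, Rainone and Sims \cite[Theorem~7.4]{RS}, and independently
B\"onicke and Li~\cite{BL}, obtained the dichotomy when $S(G)$ is almost unperforated.
Versions beyond the ample setting appear in \cite{Ma,KMP,ACHMT}. In particular,
Kwa\'sniewski, Meyer and Prasad~\cite{KMP} need only that $S(G)$ has \emph{plain
paradoxes}, meaning that $(n+1)\theta\le n\theta$ for some $n\geq1$ implies
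$2\theta\le\theta$. For amenable groupoids the hypothesis on $S(G)$ has just been removed:
see Elek and Tim\'ar~\cite{ET}, who treat the principal case by a method of Glasner and
Liu~\cite{GL}, and Liu, Ma and Wu~\cite{LMW}.

In the other direction, Ara and Exel~\cite{AE} found non-minimal Cantor systems without
plain paradoxes, and Boldrini and Prasad~\cite{BP} found minimal, topologically free
Cantor systems whose type semigroups are not almost unperforated. This does not decide the
question, because a partial isometry in $\cstar_r(G)$ need not come from a bisection.
Indeed, it is shown in~\cite{BP} that a crossed product can have strict comparison although
the action fails dynamical comparison. Keuppens and Mart\'inez~\cite{KM} gave a groupoid
model for R{\o}rdam's algebra, but its unit space is infinite-dimensional.

We prove two theorems. Theorem~\ref{thm:groupoid} realizes every countable simple conical
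refinement monoid other than $0$ and $\NN$ as $S(G)$ for a minimal principal groupoid $G$
over the Cantor set, in such a way that clopen sets are subequivalent in $\cstar_r(G)$ only
when they are subequivalent in $S(G)$. Theorem~\ref{thm:rr0} embeds an arbitrary separable
unital simple \cstar-algebra in a simple one of real rank zero, again creating no new
subequivalences. It follows that both classes contain finite algebras that are not stably
finite (Theorem~\ref{thm:failure}). It also follows that having plain paradoxes is exactly
the condition on a type semigroup that guarantees the dichotomy
(Corollary~\ref{cor:sharp}). Finally we obtain a simple stably finite algebra of real rank
zero that is not separative and has neither stable rank one nor strict comparison
(Corollary~\ref{cor:sf}). The separativity and strict comparison problems are discussed
in~\cite{ABCPV}.

The two proofs share one idea. A would-be subequivalence is approximated by a polynomial,
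which we evaluate one variable at a time. If it is injective for all admissible values of
the variables, the Hahn--Banach theorem certifies this by a quadratic form. Triangularizing
the form in the order of evaluation then yields a subequivalence of the kind that was
assumed not to exist. The algebraic model for such statements is Bergman's work on
universal ring constructions~\cite{Be}, and the separation step is in the style of
noncommutative Positivstellens\"atze~\cite{HM}. From~\cite{BP} we take the plan of
starting with Wehrung's embedding theorem and perturbing homeomorphisms that preserve a
monoid-valued measure. Using finite pieces to make a reduced norm see non-regular
representations is an idea from \cite{HLS,Wi}.

Section~\ref{sec:prelim} collects background. Section~\ref{sec:frames} introduces the
finite approximations from which the groupoid is built, and Section~\ref{sec:witness} shows
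how to obstruct a single polynomial. The groupoid is assembled in
Section~\ref{sec:groupoid}. Section~\ref{sec:rr0}, which depends only on
Section~\ref{sec:prelim}, treats real rank zero. The counterexamples are derived in
Section~\ref{sec:applications}.

\section{Preliminaries and Notation}\label{sec:prelim}

\subsection{Monoids.}
Monoids are abelian and carry the algebraic preorder, and $0\in\NN$. A monoid is
\emph{conical} if $a+b=0$ forces $a=b=0$, and \emph{simple} if for all $a$ and all $b\ne0$
there is $k$ with $a\le kb$. It has \emph{refinement} if whenever
$\sum_ia_i=\sum_jb_j$ there are $c_{ij}$ with $a_i=\sum_jc_{ij}$ and $b_j=\sum_ic_{ij}$. A
homomorphism $\phi$ \emph{reflects the order} if $\phi(a)\le\phi(b)$ implies $a\le b$.

\begin{theorem}[Wehrung~\cite{We1}]\label{thm:wehrung}
Every countable simple conical monoid has an order-reflecting embedding into a countable
simple conical refinement monoid.
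\end{theorem}

(To make the target countable, pass to a countable elementary submonoid containing the
image.) Let $M$ be a simple conical refinement monoid. If $a\le kb$, then $a$ is a sum of
$k$ elements below $b$. Hence finitely many non-zero elements always have a non-zero common
lower bound. If some $b\neq0$ is not a sum of two non-zero elements, then refinement shows
that each element is $kb$ for a unique $k$, so $M\cong\NN$.

\begin{theorem}[Dobbertin and Vaught; see \cite{Do} and {\cite[Chapter~4]{We2}}]\label{thm:dobbertin}
Let $M$ be a countable conical refinement monoid and $0\ne u\in M$. There are a compact,
metrizable, totally disconnected space $X$ and a finitely additive map $\mu$ from its clopen
sets to $M$ such that:
\begin{enumerate}
\item[(i)] $\mu(X)=u$, and $\mu(U)=0$ if and only if $U=\emptyset$;
\item[(ii)] if $\mu(U)=a+b$, then $U=V\sqcup W$ for clopen sets with $\mu(V)=a$ and
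$\mu(W)=b$;
\item[(iii)] if $\mu(U)=\mu(V)$, then there is a homeomorphism $U\to V$ preserving the
measure of every clopen subset.
\end{enumerate}
\end{theorem}

We call a homeomorphism as in (iii) a \emph{$\mu$-map}, and extend $\mu$ additively to
$C(X,\ZZ)^+$. If $M$ is simple and $M\not\cong\NN$, then $X$ has no isolated points by
(ii), so it is a Cantor set.

\subsection{Projections and groupoids.}
We write $V(A)$ for the Murray--von Neumann monoid of a \cstar-algebra $A$. By polar
decomposition, projections $p,q\in M_n(A)$ satisfy $p\precsim q$ if and only if
$T^*T\ge cp$ for some $T\in qM_n(A)p$ and $c>0$. If $A$ is simple, then the class of an
infinite projection dominates every element of $V(A)$~\cite{Cu}. For self-adjoint $a$ we
write $a=a_+-a_-$ with $a_\pm\geq0$ orthogonal. Representations and inclusions of unital
algebras are unital.

Groupoids are locally compact, Hausdorff and second countable. An \'etale groupoid $G$ is
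\emph{ample} if its unit space $X$ is totally disconnected, \emph{minimal} if all orbits are
dense, and \emph{principal} if all isotropy groups are trivial. For ample $G$, the
\emph{type semigroup} $S(G)$ of~\cite{RS} is the quotient of $C_c(X,\ZZ)^+$ that identifies
$\sum_i\ch_{s(B_i)}$ with $\sum_i\ch_{r(B_i)}$ for all finite families of compact open
bisections $B_i$. There is a homomorphism
\[
\iota:S(G)\to V(\cstar_r(G)),\qquad [\ch_U]\mapsto[\ch_U].
\]

Let $\ell^2(X)$ be taken with respect to counting measure. Functions on $X$ act on it by
multiplication, and a partial bijection $\gamma$ of $X$ gives a partial isometry
$v_\gamma:\delta_x\mapsto\delta_{\gamma x}$. If $G$ is principal, then $\ell^2(X)$ is a sum
of regular representations, one for each orbit. So $\cstar_r(G)$ is the closed span of the
$v_\gamma$, as $\gamma$ ranges over the maps induced by compact open bisections. If $G$ is
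also minimal, then $\cstar_r(G)$ is simple~\cite{Ren}.

\subsection{Polynomials and programs.}\label{sec:programs}
Let $D$ be a unital subalgebra of a \cstar-algebra $A$ and let $E$ be a set of variables.
A \emph{polynomial} is a finite sum of formal products $a_ke_k\cdots a_1e_1a_0$ with
$a_i\in D$ and $e_i\in E$. Let $T$ be an $n\times n$ matrix of polynomials. Given a
representation of $A$ on $H$ and contractions $v=(v_e)_{e\in E}$ on $H$, we obtain an
operator $T(v)$ on $H^n$.

To compute $T(v)z_0$, apply the variables one occurrence at a time and store the results as
$z_1,\dots,z_N$. Write $z=(z_0,z_1,\dots,z_N)\in H^n\oplus H^N$. This procedure gives
variables $e_1,\dots,e_N$, rows $y_1,\dots,y_N\in M_{1,n+N}(D)$ and a matrix
$o\in M_{n,n+N}(D)$, all independent of $H$ and $v$, such that $y_tz$ involves only
$z_0,\dots,z_{t-1}$, and
\begin{equation}\label{eq:program}
z_t=v_{e_t}y_tz\quad(1\le t\le N)\qquad\Longrightarrow\qquad T(v)z_0=oz.
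\end{equation}
We call these data a \emph{program} for $T$. Each $z_0$ extends to a unique solution of the
equations on the left. Comparing an arbitrary $z$ with that solution, by induction on $t$,
gives a constant $C\ge1$ depending only on the program such that
\begin{equation}\label{eq:stable}
\|z\|\le C(\|z_0\|+\eta)\quad\text{and}\quad\|T(v)z_0-oz\|\le C\eta,
\end{equation}
where $\eta=\max_t\|z_t-v_{e_t}y_tz\|$.

\section{Frames and their realizations}\label{sec:frames}

In Sections~\ref{sec:frames}--\ref{sec:groupoid} we fix a countable simple conical
refinement monoid $M\not\cong\NN$, a non-zero $u\in M$, and $(X,\mu)$ as in
Theorem~\ref{thm:dobbertin}. Polynomials have coefficients in the algebra $D$ of locally
constant functions $X\to\CC$.

\begin{definition}
A \emph{frame} is a finite set $E$ of letters, with a fixed-point-free involution
$e\mapsto\bar e$ and clopen sets $S_e\subseteq X$ satisfying $\mu(S_e)=\mu(S_{\bar e})$. A
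\emph{realization} of $E$ is a family $g$ of $\mu$-maps $g_e:S_e\to S_{\bar e}$ with
$g_{\bar e}=g_e^{-1}$. The set of realizations is denoted by $\R(E)$.
\end{definition}

For a word $w=e_L\cdots e_1$, let $g_w=g_{e_L}\cdots g_{e_1}$ on its natural domain. The
empty word gives the identity of $X$. The word is \emph{reduced} if $e_{j+1}\ne\bar e_j$
for all $j$. For a matrix $T$ of polynomials in the variables $E$, let $T(g)$ be its value
at the operators $v_{g_e}$ on $\ell^2(X)$.

List the clopen sets as $U_1,U_2,\dots$. Define the distance between distinct
$g,g'\in\R(E)$ to be $2^{-k}$, where $k$ is least such that
$g_e(U_k\cap S_e)\ne g'_e(U_k\cap S_e)$ for some $e$. The space $\R(E)$ is non-empty by
Theorem~\ref{thm:dobbertin} and complete by Stone duality. The image under $g_w$ of a given
clopen set is a locally constant function of $g$. If $g_w$ has no fixed point in a clopen
set $V$, then $V$ is a finite union of clopen sets each disjoint from its image. So having
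no fixed point in $V$ is an open condition on $g$.

\begin{definition}
A \emph{substitution} is a map $\Phi:\R(E')\to\R(E)$ with the following property. For each
$e\in E$ there is a finite set of words $w$ over $E'$, of length at most $2$, such that for
every $g'\in\R(E')$ the map $(\Phi g')_e$ is the disjoint union of the maps $g'_w$.
\end{definition}

Substitutions are continuous, and if $T$ is a matrix of polynomials over $E$, then
$T\circ\Phi$ is given by one over $E'$. Forgetting a pair of letters is a substitution.

\begin{lemma}\label{lem:cut}
Every non-empty open subset of $\R(E)$ contains the image of a substitution.
\end{lemma}
\begin{proof}
Given $g$ and $k$, partition each $S_e$ into clopen pieces on which
$\ch_{U_1},\dots,\ch_{U_k}$ are constant, in such a way that $g_e$ carries the partition of
$S_e$ to that of $S_{\bar e}$. Let $E'$ have one letter for each piece, paired as $g$ pairs
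them. Gluing is a substitution whose image lies within distance $2^{-k}$ of $g$.
\end{proof}

The next two lemmas will be used to remove isotropy.

\begin{lemma}\label{lem:derange}
If $\gamma$ is a $\mu$-map with domain $V\neq\emptyset$, then there is a $\mu$-map
$\theta:V\to V$ such that $\gamma\theta$ has no fixed point.
\end{lemma}
\begin{proof}
Split $V$ into two non-empty clopen sets. By simplicity and refinement, each can be cut into
pieces whose measure is at most that of the other. So there are a clopen partition
$V=V_1\sqcup\dots\sqcup V_m$ and $\mu$-maps $\tau_i$ from $V_i$ onto subsets of
$V\setminus V_i$.

If $x\in V_1$ is fixed by $\gamma$, then $\gamma\tau_1x\ne x$ and $\gamma x\ne\tau_1x$. By
compactness, both inequalities hold on a clopen set $U\subseteq V_1$ containing all such
$x$. Let $\theta_1$ be $\tau_1$ on $U$, $\tau_1^{-1}$ on $\tau_1U$, and the identity on the
rest of $V$. Then $\gamma\theta_1$ has no fixed point in $U\cup\tau_1U$ and agrees with
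$\gamma$ elsewhere. Thus its fixed points are fixed points of $\gamma$ lying outside $V_1$.
Repeat with $V_2,\dots,V_m$.
\end{proof}

Call $g\in\R(E)$ \emph{$L$-free} if $g_w$ has no fixed point for any non-empty reduced word
$w$ of length at most $L$.

\begin{lemma}\label{lem:free}
For every $L$, the $L$-free realizations form a dense open subset of $\R(E)$.
\end{lemma}
\begin{proof}
Openness was noted above. For density we use induction on $L$. It suffices to take a
reduced word $w=e_L\cdots e_1$ and a non-empty open set $O$ of $(L-1)$-free realizations,
and to find a member of $O$ for which $w$ has no fixed point.

Pick $g\in O$. If $g_wx=x$, then the points $g_{e_j\cdots e_1}x$, $0\le j<L$, are distinct.
So the fixed points of $g_w$ are covered by finitely many clopen subsets $V$ of its domain
such that the sets $V_j=g_{e_j\cdots e_1}V$, $0\le j<L$, are pairwise disjoint. Shrink $O$
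around $g$ so that the domain of $g'_w$ and all the sets $V_j$ are independent of
$g'\in O$, and so that $g'_w$ has no fixed point outside the cover. It is now enough to
show, for each $V$, that the $g'$ for which $g'_w$ has no fixed point in $V$ are dense in
$O$.

Given $g'\in O$, apply Lemma~\ref{lem:derange} to $g'_w$ on each piece of a fine clopen
partition of $V$. This gives a $\mu$-map $\theta$ of $X$, preserving the pieces and fixing
$X\setminus V$ pointwise, such that $g'_w\theta$ has no fixed point in $V$. Replace
$g'_{e_1}$ by $g'_{e_1}\theta$, and change its inverse accordingly. The resulting $g''$ is
as close to $g'$ as we wish. The letter $e_1$ has changed only on $V_0$, and $\bar e_1$ only
on $V_1$. For $j\ge2$ the letter $e_j$ is applied on $V_{j-1}$, and $e_2\ne\bar e_1$. Hence
$g''_w=g'_w\theta$ on $V$.
\end{proof}

\section{Finite obstructions to comparison}\label{sec:witness}

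Throughout this section, $E$ is a frame, $T$ is an $n\times n$ matrix of polynomials over
$E$, and $p,q\in M_n(D)$ are diagonal projections whose rank functions satisfy
\begin{equation}\label{eq:notle}
\mu(\rk p)\not\le\mu(\rk q).
\end{equation}
Our aim is to prevent $qT(g)$ from being bounded below on the range of $p$.

Fix a program for $qT$. We may assume that $o=qo$ and $y_t=\ch_{S_{e_t}}y_t$. For $x\in X$
put
\[
Z_x=p(x)\CC^n\oplus\bigoplus_{t=1}^N\ch_{S_{\bar e_t}}(x)\,\CC\subseteq\CC^{n+N},
\qquad K_x=Z_x\cap\ker o(x).
\]
For $e\in E$ let $J_e=J_{\bar e}=\{t:e_t\in\{e,\bar e\}\}$, and define
$\alpha_e(x):Z_x\to\CC^{J_e}$ by
\[
(\alpha_e(x)z)_t=\begin{cases}y_t(x)z&\text{if }e_t=e,\\ z_t&\text{if }e_t=\bar e.\end{cases}
\]
All these objects are locally constant in $x$, and $\alpha_e(x)=0$ for $x\notin S_e$. If
$z\in\ell^2(X)^{n+N}$ satisfies $z(x)\in Z_x$ for all $x$, and $e=e_t$, then
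\begin{equation}\label{eq:gate}
z_t-v_{g_e}y_tz=(\alpha_{\bar e}z-v_{g_e}\alpha_ez)_t .
\end{equation}

The next lemma is the source of the obstruction. The \emph{positive index} of a Hermitian
form is the largest dimension of a subspace on which it is positive definite. It is
additive over direct sums and cannot increase under pullback by a linear map.

\begin{lemma}\label{lem:inertia}
Let $g\in\R(E)$. For $e\in E$, let $h_e$ be a continuous function from $S_e$ to the
Hermitian $J_e\times J_e$ matrices, and suppose that $h_{\bar e}\circ g_e=-h_e$. Then there
is $x\in X$ such that the form
\[
Q^h_x(z)=\sum_{e\,:\,x\in S_e}\langle h_e(x)\alpha_e(x)z,\alpha_e(x)z\rangle
\]
is not positive definite on $K_x$. (A form on the zero space counts as positive definite.)
\end{lemma}
\begin{proof}
Suppose that $Q^h_x$ is positive definite on $K_x$ for every $x$. By compactness this
survives small uniform perturbations of $h$. So we may assume that each $h_e$ is locally
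constant, and that $h_e(x)$ is non-degenerate on $\CC^{J_e\cap[k,N]}$ for every $k$.

Call $t\in J_e$ \emph{positive} for $h_e(x)$ if the positive index of $h_e(x)$ on
$\CC^{J_e\cap[t,N]}$ exceeds that on $\CC^{J_e\cap(t,N]}$. The positive index on
$\CC^{J_e\cap[k,N]}$ is then the number of positive $t\ge k$. By non-degeneracy, each $t$ is
positive for exactly one of $h_e(x)$ and $-h_e(x)$. For $1\le t\le N$ define
\[
A_t=\{x\in S_{e_t}:t\text{ is positive for }h_{e_t}(x)\},
\]
\[
a_t=\ch_{A_t},\qquad b_t=\ch_{g_{e_t}A_t},\qquad r_t=\ch_{S_{\bar e_t}},
\]
and set $b_0=r_0=\rk p$. For $t\ge1$ we have $\mu(a_t)=\mu(b_t)$, and $r_t-b_t$ is the
indicator of the set of $x\in S_{\bar e_t}$ such that $t$ is positive for
$h_{\bar e_t}(x)$.

Fix $x$ and $0\le k\le N$, and let $Z_x^k=\{z\in Z_x:z_j=0\text{ for }j<k\}$. This space has
dimension $\sum_{t\ge k}r_t(x)$, and $K_x\cap Z^k_x$ has codimension at most $\rk q(x)$ in
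it. On $Z_x^k$ we have $y_t(x)z=0$ for $t\le k$. Hence $\alpha_e(x)$ maps $Z_x^k$ into
$\CC^{J_e\cap[k,N]}$, and even into $\CC^{J_e\cap(k,N]}$ if $k\geq 1$ and $e=e_k$. Bounding
the positive index of $Q^h_x$ on $Z^k_x$ from below and from above, we obtain the pointwise
inequality
\[
\sum_{t\ge k}r_t-\rk q\ \le\ \sum_{t>k}a_t+\sum_{t\ge k}(r_t-b_t).
\]
In other words,
\[
f_k:=\rk q+\sum_{t>k}(a_t-b_t)\ \ge\ b_k\qquad(0\le k\le N).
\]
For $k\ge1$ we have $f_{k-1}=(f_k-b_k)+a_k$ with $f_k-b_k\ge0$, so
$\mu(f_{k-1})=\mu(f_k)$. Therefore
$\mu(\rk p)\le\mu(f_0)=\mu(f_N)=\mu(\rk q)$, contradicting~\eqref{eq:notle}.
\end{proof}

We now dualize this statement and then make it finite, using variants of the Gaussian and
Maharam extensions of ergodic theory. We regard $\alpha_e$ as the function
$(x,z)\mapsto\alpha_e(x)z$. Call a Borel function $\phi:\CC^{J_e}\to[0,\infty]$
\emph{$2$-homogeneous} if $\phi(0)=0$ and $\phi(sv)=s^2\phi(v)$ for $s>0$.

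\begin{lemma}\label{lem:gauss}
There is a probability measure $\Lambda$ on $\{(x,z):z\in K_x,\ |z|=1\}$ such that
\[
\int\phi(\alpha_e)\,d\Lambda=\int\phi(\alpha_{\bar e})\,d\Lambda
\]
for every $e\in E$ and every $2$-homogeneous $\phi$.
\end{lemma}
\begin{proof}
Fix $g\in\R(E)$, and consider the \cstar-algebra of continuous sections of
$x\mapsto\operatorname{End}(K_x)$. By Lemma~\ref{lem:inertia} it is non-zero, and the forms
$Q^h$ define a real subspace of its self-adjoint part that misses the open cone of positive
invertible elements. By the Hahn--Banach theorem, some state vanishes on this subspace.
Write it as $b\mapsto\int\Tr(\rho(x)b(x))\,d\nu(x)$, where $\nu$ is a probability measure
and $\rho(x)$ is a density matrix on $K_x$. Let $\Theta_e$ be the matrix-valued measure
$\alpha_e(x)\rho(x)\alpha_e(x)^*\,d\nu(x)$ on $S_e$. Testing against families $h$ supported
on one pair $\{e,\bar e\}$ gives
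\begin{equation}\label{eq:theta}
(g_e)_*\Theta_e=\Theta_{\bar e}.
\end{equation}

For a positive semidefinite matrix $\Sigma$, let $\gamma_\Sigma$ be the centred complex
Gaussian measure with covariance $\Sigma$. Put
$\Lambda_0=\int\delta_x\times\gamma_{\rho(x)}\,d\nu(x)$. Given $\phi$, the function
$F(\Sigma)=\int\phi\,d\gamma_\Sigma$ satisfies $F(0)=0$ and $F(s\Sigma)=sF(\Sigma)$ for
$s>0$. Writing $\nu_e=\Tr\Theta_e$, we therefore have
\[
\int\phi(\alpha_e)\,d\Lambda_0=\int F\Big(\frac{d\Theta_e}{d\nu}\Big)d\nu
=\int F\Big(\frac{d\Theta_e}{d\nu_e}\Big)d\nu_e .
\]
By \eqref{eq:theta}, the last expression is the same for $e$ and $\bar e$. Take $\Lambda$
to be the image of the probability measure $|z|^2\,d\Lambda_0$ under
$(x,z)\mapsto(x,z/|z|)$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $\delta>0$. There are a finite set $\Omega$, points $x_\omega\in X$ and vectors
$z_\omega\in K_{x_\omega}$ for $\omega\in\Omega$, subsets
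$\Omega_e\subseteq\{\omega:x_\omega\in S_e\}$, and bijections
$\sigma_e:\Omega_e\to\Omega_{\bar e}$ with $\sigma_{\bar e}=\sigma_e^{-1}$, such that for
every $e\in E$,
\begin{equation}\label{eq:finite}
\sum_{\omega\in\Omega_e}|\alpha_e(\omega)-\alpha_{\bar e}(\sigma_e\omega)|^2
+\sum_{\omega\notin\Omega_e}|\alpha_e(\omega)|^2<\delta^2\sum_{\omega\in\Omega}|z_\omega|^2 .
\end{equation}
Here $\alpha_e(\omega)$ stands for $\alpha_e(x_\omega)z_\omega$.
\end{lemma}
\begin{proof}
For $R>1$, let $m$ be the image of $\Lambda\times s^{-3}ds|_{[1,R]}$ under
$(x,z,s)\mapsto(x,sz)$. Its total mass $\|m\|$ is at most $1/2$, whereas
$\int|z|^2\,dm=\log R$. Let $m_e$ be the restriction of $(\alpha_e)_*m$ to
$\CC^{J_e}\setminus\{0\}$. Define another measure $m'_e$ on that set by
\[
\int\psi\,dm'_e=\int\!\!\int_0^\infty\psi(s\alpha_e)\,\ch_{[1,R]}(s|\alpha_e|)\,
\frac{ds}{s^3}\,d\Lambda\qquad(\psi\ge0).
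\]
The inner integral is a $2$-homogeneous function of $\alpha_e$, so $m'_e=m'_{\bar e}$.
Moreover,
\begin{align*}
\int|v|^2\,d|m_e-m_e'|(v)
&\le\int|\alpha_e|^2\int_0^\infty\big|\ch_{[1,R]}(s)-\ch_{[1,R]}(s|\alpha_e|)\big|\,
\frac{ds}{s}\,d\Lambda\\
&\le\int2|\alpha_e|^2\,\big|\log|\alpha_e|\big|\,d\Lambda\ \le\ c,
\end{align*}
where $c<\infty$ is independent of $R$ and $e$, since the $\alpha_e$ are bounded on the
support of $\Lambda$. Thus $\int|v|^2\,d|m_e-m_{\bar e}|\le2c$. Fix $R$ with
$\delta^2\log R>4c+3$.

Let $(x_\omega,z_\omega)$, $\omega=1,2,\dots$, be independent samples from $m/\|m\|$, and
let $\Omega=\{1,\dots,\ell\}$. For each pair $\{e,\bar e\}$, partition a bounded subset of
$\CC^{J_e}\setminus\{0\}$ carrying $m_e+m_{\bar e}$ into finitely many Borel sets $Y$ of
diameter at most $1$. For each $Y$, let $\sigma_e$ match as many as possible of the
$\omega\in\Omega$ having $\alpha_e(\omega)\in Y$ bijectively with elements
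$\omega'\in\Omega$ having $\alpha_{\bar e}(\omega')\in Y$. Put
$\sigma_{\bar e}=\sigma_e^{-1}$. Since $0\notin Y$, every $\omega$ in the domain $\Omega_e$
of $\sigma_e$ has $x_\omega\in S_e$.

Multiply both sides of \eqref{eq:finite} by $\|m\|/\ell$ and let $\ell\to\infty$. By the law
of large numbers, almost surely the right side tends to $\delta^2\log R$, while the upper
limit of the left side is at most
\[
\|m\|+\sum_Y\sup_{v\in Y}|v|^2\,|m_e(Y)-m_{\bar e}(Y)|
\le\tfrac12+\int(2|v|^2+2)\,d|m_e-m_{\bar e}|\le4c+3 .
\]
So \eqref{eq:finite} holds for all $e$ once $\ell$ is large.
\end{proof}

It remains to insert this finite configuration into $X$ while preserving $\mu$.

\begin{proposition}\label{prp:implant}
There is a substitution $\Phi:\R(E')\to\R(E)$ such that for every $g$ in its image, some
unit vector $\xi\in p\,\ell^2(X)^n$ satisfies $\|qT(g)\xi\|<1/2$.
\end{proposition}
\begin{proof}
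Let $C$ be as in \eqref{eq:stable}, and apply Lemma~\ref{lem:finite} with
$\delta=1/(10C^2)$. Partition $X$ into clopen cells on which $p$, $o$, the $y_t$ and the
$\ch_{S_e}$ are constant. Moving $x_\omega$ within its cell does not affect the conclusion of
that lemma.

Choose a $1$-free $g^\circ\in\R(E)$. The cells are infinite, so we may assume that the
$x_\omega$ are distinct and that no $g^\circ_e$ maps a point of
$\{x_\omega:\omega\in\Omega\}$ into this set. Take disjoint clopen neighbourhoods of the
$x_\omega$, inside their cells, whose union has the same property. Their measures have a
non-zero common lower bound, so they contain non-empty clopen sets $W_\omega$ which all have
the same measure. Put $W_e=\bigcup_{\omega\in\Omega_e}W_\omega\subseteq S_e$. The sets
$g^\circ_eW_e$ and $W_{\bar e}$ are \emph{disjoint} subsets of $S_{\bar e}$ of equal measure.
Hence, with no need for cancellation in $M$,
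\[
\mu(S_e\setminus W_e)=\mu(S_{\bar e}\setminus g^\circ_eW_e)=\mu(S_{\bar e}\setminus W_{\bar e}).
\]

Let $W$ be any one of the $W_\omega$. Define a frame $E'$ with a letter $e'$ for each
$e\in E$, paired as in $E$, and a pair of letters $\omega,\bar\omega$ for each
$\omega\in\Omega$, where
\[
S_{e'}=S_e\setminus W_e,\qquad S_\omega=W,\qquad S_{\bar\omega}=W_\omega .
\]
The formula
\[
(\Phi g')_e=g'_{e'}\sqcup\bigsqcup_{\omega\in\Omega_e}g'_{\sigma_e\omega}(g'_\omega)^{-1}
\]
defines a substitution.

Let $g=\Phi g'$ and pick $x\in W$. Let $z\in\ell^2(X)^{n+N}$ take the value $z_\omega$ at
$g'_\omega x$ for $\omega\in\Omega$, and vanish elsewhere. Then $pz_0=z_0$ and $oz=0$. The
vector $v_{g_e}\alpha_ez-\ch_{W_{\bar e}}\alpha_{\bar e}z$ has squared norm equal to the left
side of \eqref{eq:finite}. The vector $(1-\ch_{W_{\bar e}})\alpha_{\bar e}z$ has norm less
than $\delta\|z\|$, by \eqref{eq:finite} for $\bar e$. So by \eqref{eq:gate}, the error
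$\eta$ in \eqref{eq:stable} is at most $2\delta\|z\|$. It follows that
$0<\|z\|\le2C\|z_0\|$, and then that
\[
\|qT(g)z_0\|\le2C\delta\|z\|\le4C^2\delta\|z_0\|<\tfrac12\|z_0\|.\qedhere
\]
\end{proof}

\section{Groupoids with prescribed type semigroup}\label{sec:groupoid}

We can now prove the first of our two theorems.

\begin{theorem}\label{thm:groupoid}
Let $M\not\cong\NN$ be a countable simple conical refinement monoid, and let
$0\ne u\in M$. There is a minimal, principal, ample groupoid $G$ whose unit space is a Cantor
set $X$, such that
\begin{enumerate}
\item[(i)] there is an isomorphism $S(G)\cong M$ carrying $[\ch_X]$ to $u$; and
\item[(ii)] the map $\iota:S(G)\to V(\cstar_r(G))$ reflects the order.
\end{enumerate}
\end{theorem}
\begin{proof}
Call a polynomial \emph{rational} if its coefficients take values in
$\mathbb{Q}+i\mathbb{Q}$. Starting from the empty frame $E_0$, we choose frames $E_k$ and
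substitutions $\Phi_k:\R(E_{k+1})\to\R(E_k)$. Write
$\Phi_{j,k}=\Phi_j\circ\dots\circ\Phi_{k-1}:\R(E_k)\to\R(E_j)$. We impose the following
requirements.
\begin{enumerate}
\item[(a)] For all clopen $U,V$ with $\mu(U)=\mu(V)$, some $E_k$ has a letter $e$ with
$S_e=U$ and $S_{\bar e}=V$.
\item[(b)] For all $j$ and $n$, all diagonal projections $p,q\in M_n(D)$ satisfying
\eqref{eq:notle}, and every $n\times n$ matrix $T$ of rational polynomials over $E_j$, there
is $k\ge j$ such that $\Phi_k$ is obtained by applying Proposition~\ref{prp:implant} to
$T\circ\Phi_{j,k}$.
\item[(c)] For infinitely many $k$, the image of $\Phi_k$ consists of $4^k$-free
realizations, and the image of $\Phi_{j,k+1}$ has diameter at most $1/k$ for every $j\le k$.
\end{enumerate}
An instance of (a) is met by adding a pair of letters. An instance of (b) can be met at any
stage $k\ge j$. The condition in (c) can be met at any stage $k\geq1$, by
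Lemmas~\ref{lem:cut} and~\ref{lem:free} and continuity of the $\Phi_{j,k}$. Each stage
creates only countably many requirements, so a diagonal enumeration meets them all.

For fixed $j$, the images of the $\Phi_{j,k}$ are non-empty and decreasing, and their
diameters tend to $0$. By completeness their closures meet in a single point
$g^j\in\R(E_j)$. Continuity gives $g^j=\Phi_j(g^{j+1})$.

Let $G$ be the set of germs of the maps $g^j_w$, for all $j$ and all words $w$ over $E_j$,
with the germ topology. If $k\ge j$, then $g^j_w$ agrees near each point of its domain with
some $g^k_{w'}$, where $w'$ is reduced and $|w'|\le2^k|w|$. Hence $G$ is a second countable
\'etale groupoid with unit space $X$. Suppose that $g^j_wx=x$. Choose $k\geq j$ as in (c)
with $2^k\ge|w|$. Since $g^k$ is $4^k$-free, the word $w'$ at $x$ is empty, so the germ is a
unit. Thus $G$ is principal. The continuous map $(r,s):G\to X\times X$ is then injective, so
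$G$ is Hausdorff.

Compact open bisections of $G$ induce $\mu$-maps, so $\mu$ descends to a homomorphism
$S(G)\to M$. It is surjective because each element of $M$ is a sum of elements below $u$,
and these are measures of clopen sets. Suppose that $\sum_i\mu(V_i)=\sum_j\mu(W_j)$.
Refinement and Theorem~\ref{thm:dobbertin}(ii) give partitions $V_i=\bigsqcup_jV_{ij}$ and
$W_j=\bigsqcup_iW_{ij}$ with $\mu(V_{ij})=\mu(W_{ij})$. By (a), $\sum_i\ch_{V_i}$ and
$\sum_j\ch_{W_j}$ have the same class in $S(G)$. This proves (i). If $U$ is clopen and
non-empty, then $[\ch_X]\le k[\ch_U]$ for some $k$, so every orbit meets $U$. Hence $G$ is
minimal.

For (ii), represent two elements of $S(G)$ as $[\rk p]$ and $[\rk q]$ for diagonal
projections $p,q\in M_n(D)$. Suppose that $v\in M_n(\cstar_r(G))$ satisfies $v^*v=p$ and
$qv=v$. By compactness, every compact open bisection is given piecewise by words in a single
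$g^j$. So there are $j$ and a matrix $T$ of rational polynomials over $E_j$ with
$\|T(g^j)-v\|<1/2$. Then $\|qT(g^j)\xi\|>1/2$ for every unit vector
$\xi\in p\,\ell^2(X)^n$. Now $T(g^j)=(T\circ\Phi_{j,k})(g^k)$, and $g^k$ lies in the image of
$\Phi_k$, for all $k\geq j$. By (b), condition \eqref{eq:notle} must fail. That is,
$[\rk p]\le[\rk q]$ in $S(G)$.
\end{proof}

\begin{remark}
Part (i) is a version for principal groupoids of the realization results in
\cite[Chapter~4]{We2} and~\cite{BP}. It is part (ii) that carries the behaviour of $M$ over
to the \cstar-algebra.
\end{remark}

\section{\texorpdfstring{\cstar}{C*}-algebras of real rank zero}\label{sec:rr0}

A unital \cstar-algebra has \emph{real rank zero} if its invertible self-adjoint elements
are dense among the self-adjoint elements. We will reach real rank zero by repeatedly
adjoining a projection that separates the positive and negative parts of a self-adjoint
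element. The counterpart of Lemma~\ref{lem:inertia} says that doing so freely creates no
subequivalences. In this section, polynomials have one variable and coefficients in $A$.

\begin{lemma}\label{lem:split}
Let $A$ be a separable unital \cstar-algebra and $a=a^*\in A$. Let $p,q\in M_n(A)$ be
projections with $p\not\precsim q$, and let $T$ be an $n\times n$ matrix of polynomials.
Then there are a representation of $A$ on a separable Hilbert space $H$, a projection $P$ on
$H$ with $Pa=a_+$, and a unit vector $\xi\in pH^n$ with $qT(P)\xi=0$.
\end{lemma}
\begin{proof}
Put $p'=p\oplus1_N$, where $N$ is the length of a program for $qT$. Since only inputs
$z_0\in pH^n$ matter, we may take $y_t=y_tp'$ and $o=qop'$. Let $c_t$ be the row with
$c_tz=z_t$, and let $d_t=y_t-c_t$. In the corner $p'M_{n+N}(A)p'$, consider the elements
$c_s^*d_t$ for $1\le s,t\le N$, together with
\[
b=o^*o+\sum_{t=1}^N\big(c_t^*a_-^2c_t+d_t^*a_+^2d_t\big).
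\]

Suppose first that some state of the corner vanishes on all these elements. The GNS
construction gives a representation of $A$ on a separable space $H$ and a unit vector
$z\in p'H^{n+N}$ with
\[
oz=0,\qquad a_-c_tz=0,\qquad a_+d_tz=0,\qquad c_sz\perp d_tz\qquad(1\le s,t\le N).
\]
Let $P$ be the projection onto the closed span of $a_+H$ and the vectors $c_sz$. It
annihilates $a_-H$ and every $d_tz$. Hence $Pa=a_+$ and $Py_tz=c_tz=z_t$. By
\eqref{eq:program} we have $qT(P)z_0=0$, and $z_0\ne0$ by \eqref{eq:stable}. So the lemma
holds in this case.

Suppose now that there is no such state. We will show that $p\precsim q$. The vectors
$\big(\varphi(b),(\varphi(c_s^*d_t))_{s,t}\big)$, as $\varphi$ ranges over the states, form a
compact convex subset of $\mathbb{R}\times M_N(\CC)$ not containing $0$. By separation, there
are $\lambda\in\mathbb{R}$ and a \emph{scalar} matrix $k\in M_N(\CC)$ with
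\begin{equation}\label{eq:certificate}
\lambda b+\re\sum_{s,t}k_{st}\,c_s^*d_t\ \ge\ p'.
\end{equation}
As $b\geq0$, we may take $\lambda>0$. After doubling $\lambda$ and $k$ and perturbing $k$,
we may also assume that all lower right principal minors of $k$ are non-zero. Gaussian
elimination then gives $k=l^*\operatorname{diag}(\kappa_1,\dots,\kappa_N)\,m$, where
$\kappa_j\ne0$ and $l,m$ are lower triangular with ones on the diagonal. Put
\[
\tilde c_j=\sum_{s\le j}l_{js}c_s,\qquad\tilde d_j=\sum_{t\le j}m_{jt}d_t,\qquad
\tilde y_j=\tilde c_j+\tilde d_j .
\]
Then $\sum_{s,t}k_{st}c_s^*d_t=\sum_j\kappa_j\tilde c_j^*\tilde d_j$. Since $c_j+d_j=y_j$,
the expression $\tilde y_jz$ involves only $z_0,\dots,z_{j-1}$.

Choose $\zeta_j\in\{i\bar\kappa_j,-i\bar\kappa_j\}$ that is not a negative real number. For
$\delta>0$, let $\chi:\mathbb{R}\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-\delta]$
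and to $1$ on $[\delta,\infty)$. Define
\[
f_j=\frac{\chi}{\chi+\zeta_j(1-\chi)} .
\]
The denominator lies on the segment from $1$ to $\zeta_j$, which avoids $0$. So $f_j$ is
continuous and bounded independently of $\delta$, and both $\|a_-f_j(a)\|$ and
$\|a_+(1-f_j(a))\|$ are $O(\delta)$. The point of this choice is that
\begin{equation}\label{eq:circle}
\re\big(\kappa_j\bar f_j(1-f_j)\big)
=\frac{\re(\kappa_j\zeta_j)\,\chi(1-\chi)}{|\chi+\zeta_j(1-\chi)|^2}=0 .
\end{equation}

Define $Z\in p'M_{n+N,n}(A)p$ as follows. Its top block is $Z_0=p$, and its remaining rows
are given recursively by
\[
Z_j=f_j(a)\,\tilde y_jZ-\sum_{s<j}l_{js}Z_s .
\]
The right side involves only $Z_0,\dots,Z_{j-1}$, and $\|Z\|$ is bounded independently of
$\delta$. By construction,
\[
\tilde c_jZ=f_j(a)\,\tilde y_jZ\qquad\text{and}\qquad\tilde d_jZ=(1-f_j(a))\,\tilde y_jZ .
\]
So \eqref{eq:circle} gives $\re\big(\kappa_j(\tilde c_jZ)^*\tilde d_jZ\big)=0$. The $c_t$ are
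fixed scalar combinations of the $\tilde c_j$, and the $d_t$ of the $\tilde d_j$. Hence
$\|a_-c_tZ\|$ and $\|a_+d_tZ\|$ are $O(\delta)$. Multiplying \eqref{eq:certificate} by $Z^*$
on the left and $Z$ on the right, we obtain
\[
p\le Z^*Z\le\lambda(oZ)^*(oZ)+O(\delta^2)\,p .
\]
Since $oZ\in qM_n(A)p$, taking $\delta$ small gives $p\precsim q$, a contradiction.
\end{proof}

To obtain simple algebras we need obstructions that survive in every quotient. For
$h=h^*\in A$, say that a projection $P$ in a \cstar-algebra containing $A$ \emph{follows} $h$
if
\[
P(h-\tfrac23)_+=(h-\tfrac23)_+\qquad\text{and}\qquad P(h-\tfrac13)_-=0 .
\]
In a faithful representation, this means that
$\ch_{(2/3,\infty)}(h)\le P\le\ch_{[1/3,\infty)}(h)$. In particular,
\begin{equation}\label{eq:follow}
P\le9h^2\qquad\text{and}\qquad1-P\le9(1-h)^2 .
\end{equation}

\begin{lemma}\label{lem:persist}
Let $A$ be separable, unital, simple and infinite-dimensional. Let $h=h^*\in A$, and let
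$p,q,T$ be as in Lemma~\ref{lem:split}. There is a self-adjoint $h'\in A$ such that whenever
$B\supseteq A$ and $P\in B$ is a projection following $h'$:
\begin{enumerate}
\item[(i)] $P$ follows $h$; and
\item[(ii)] in some representation of $B$ there is a unit vector $\xi=p\xi$ with
$\|qT(P)\xi\|<1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $A$ irreducibly on $H$, and put $a=h-\frac12$. Every non-zero representation of
$A$ is faithful and its image contains no non-zero compact operator. By Voiculescu's
theorem~\cite{Vo}, any two such representations on separable spaces are approximately
unitarily equivalent. So Lemma~\ref{lem:split} yields projections $P_i$ on $H$ and unit
vectors $\xi_i\in H^n$ with
\[
\|P_ia-a_+\|\to0,\qquad\|p\xi_i-\xi_i\|\to0,\qquad\|qT(P_i)\xi_i\|\to0 .
\]
Let $F_-,F_0,F_+$ be the spectral projections of $h$ for $(-\infty,\frac13]$,
$(\frac13,\frac23)$ and $[\frac23,\infty)$. Since $|a|\ge\frac16$ on the ranges of $F_\pm$,
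we have $\|P_iF_-\|\to0$ and $\|(1-P_i)F_+\|\to0$. Thus $\|P_i-F_+-F_0P_iF_0\|\to0$.
Applying functional calculus to $F_0P_iF_0$ for large $i$, we find a projection $Q$ and a
unit vector $\xi\in pH^n$ with
\[
F_+\le Q\le F_++F_0\qquad\text{and}\qquad\|qT(Q)\xi\|<\tfrac14 .
\]

Let $\chi$ be $0$ on $(-\infty,\frac13]$, $1$ on $[\frac23,\infty)$ and affine in between,
and put $f=\chi(1-\chi)$. By irreducibility, $\overline{f(h)Af(h)}$ is strongly dense in
$\mathbb{B}(F_0H)$, which contains $Q-\chi(h)$. Kaplansky's density theorem gives
self-adjoint elements $h_i\in\chi(h)+\overline{f(h)Af(h)}$ converging strongly to $Q$. They
satisfy $h_i(h-\frac23)_+=(h-\frac23)_+$ and $h_i(h-\frac13)_-=0$. Therefore
\[
(h_i-\tfrac23)_+(h-\tfrac23)_+=\tfrac13(h-\tfrac23)_+,\qquad
(h_i-\tfrac13)_-(h-\tfrac13)_-=\tfrac13(h-\tfrac13)_-,
\]
and so (i) holds with $h'=h_i$ for any $i$.

Let $P\in B$ follow $h_i$. By extending a vector state from $A$ to $B$, we can represent $B$
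on a space containing $H$ as a subrepresentation of $A$. For $\eta\in H$, the inequalities
\eqref{eq:follow} give
\[
\|P\eta-Q\eta\|\le3\|(1-h_i)Q\eta\|+3\|h_i(1-Q)\eta\| .
\]
The right side does not depend on $B$ or $P$, and tends to $0$. Fix a program for $qT$, let
$z$ solve its equations for $Q$ with $z_0=\xi$, and apply this estimate to the finitely many
vectors $y_tz$. By \eqref{eq:stable}, $\|qT(P)\xi-qT(Q)\xi\|<\frac14$ for all large $i$,
uniformly in $B$ and $P$. Take $h'=h_i$ for such an $i$.
\end{proof}

\begin{proposition}\label{prp:step}
Let $A$ be separable, unital, simple and infinite-dimensional, and let $h=h^*\in A$. There
is a separable unital simple \cstar-algebra $A'\supseteq A$ containing a projection that
follows $h$, such that $V(A)\to V(A')$ reflects the order.
\end{proposition}
\begin{proof}
For each pair $[p]\not\le[q]$ in the countable monoid $V(A)$, choose representatives in a
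common $M_n(A)$. List all triples $(p,q,T)$ in which $T$ is an $n\times n$ matrix of
polynomials with coefficients in a fixed countable dense subset of $A$. Put $h_0=h$, and
obtain $h_{i+1}$ from $h_i$ by applying Lemma~\ref{lem:persist} to the $i$th triple. (If
there are no triples, take $h_i=h$ for all $i$.)

In a faithful representation of $A$, the projection $\ch_{(2/3,\infty)}(h_i)$ follows $h_i$,
and hence follows $h_j$ for all $j\le i$. These projections therefore increase, and their
strong limit $P$ follows every $h_j$. Let $A'$ be the quotient of $\cstar(A,P)$ by a maximal
ideal. Since $A$ is simple and unital, it embeds in $A'$. The image $P'$ of $P$ still follows
every $h_j$.

Suppose that for one of our pairs there is $v\in M_n(A')$ with $v^*v=p$ and $qv=v$. Some $T$
on the list has $\|T(P')-v\|<1/2$. Then $\|qT(P')\xi\|>1/2$ for every unit vector $\xi=p\xi$
in every representation of $A'$. This contradicts Lemma~\ref{lem:persist}(ii).
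\end{proof}

Iterating this step gives our second theorem.

\begin{theorem}\label{thm:rr0}
Every separable unital simple \cstar-algebra $A$ embeds unitally in a separable unital simple
\cstar-algebra $B$ of real rank zero, in such a way that $V(A)\to V(B)$ reflects the order.
\end{theorem}
\begin{proof}
If $A$ is finite-dimensional, take $B=A$. Otherwise, let $a\in A$ be self-adjoint and
$\varepsilon>0$. If $P$ follows $h=\frac12+a/(6\varepsilon)$, then
\[
a'=(a-\varepsilon)_+-(a+\varepsilon)_-+\varepsilon(2P-1)
\]
commutes with $P$ and satisfies $a'P\ge\varepsilon P$ and $a'(1-P)\le-\varepsilon(1-P)$. So
$a'$ is self-adjoint and invertible, and $\|a-a'\|\le2\varepsilon$.

By Proposition~\ref{prp:step} and a diagonal enumeration, there are separable unital simple
algebras $A=A_0\subseteq A_1\subseteq\cdots$ with two properties. First, each
$V(A_k)\to V(A_{k+1})$ reflects the order. Second, for every $j$, every $a$ in a countable
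dense set of self-adjoint elements of $A_j$, and every rational $\varepsilon>0$, some $A_k$
contains an invertible self-adjoint element within $2\varepsilon$ of $a$. The inductive
limit $B$ is separable, unital, simple and of real rank zero. Since
$V(B)=\varinjlim V(A_k)$, the map $V(A)\to V(B)$ reflects the order.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Finite algebras that are not stably finite}

\begin{theorem}\label{thm:failure}
Let $n\ge1$.
\begin{enumerate}
\item[(i)] There is a minimal, principal, ample groupoid $G$ with Cantor unit space such that
$M_n(\cstar_r(G))$ is finite and $M_{n+1}(\cstar_r(G))$ is properly infinite.
\item[(ii)] There is a separable unital simple \cstar-algebra $B$ of real rank zero such that
$M_n(B)$ is finite and $M_{n+1}(B)$ is properly infinite.
\end{enumerate}
In particular, the simple algebras $\cstar_r(G)$ and $B$ are neither stably finite nor purely
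infinite.
\end{theorem}
\begin{proof}
Let $M_0=\{0,1,\dots,n,\infty\}$, where any sum exceeding $n$ is $\infty$. This monoid is
simple and conical. Embed it in $M$ by Theorem~\ref{thm:wehrung}, and let $u$ be the image of
$1$. Then
\[
2(n+1)u=(n+1)u\not\le nu,
\]
so $u\neq0$ and $M\not\cong\NN$. Take $G$ from Theorem~\ref{thm:groupoid}, and take $B$ from
Theorem~\ref{thm:rr0} applied to $\cstar_r(G)$. In both algebras the class of the unit
satisfies the displayed relations. The equality says that $1_{n+1}$ is properly infinite. If
$1_n$ were infinite, it would dominate $1_{n+1}$ by simplicity. So $1_n$ is finite.
\end{proof}

\begin{remark}
By \cite[Theorem~1]{ET}, the groupoids in (i) cannot be amenable. Our arguments give no
control over exactness or nuclearity. They leave open the dichotomy for nuclear algebras of
real rank zero, for ample groupoids with exact reduced \cstar-algebra, and for crossed
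products by free minimal actions of groups on the Cantor set.
\end{remark}

\subsection{The optimal hypothesis on the type semigroup}

The type semigroup of a minimal ample groupoid is always a countable simple conical refinement
monoid (see~\cite{ABBL}). So the following result decides, for every type semigroup that can
occur, whether it forces the conclusion of \cite[Theorem~7.4(i)]{RS}.

\begin{corollary}\label{cor:sharp}
For a non-zero countable simple conical refinement monoid $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] For every minimal, topologically principal, ample groupoid $G$ with $S(G)\cong M$,
the algebra $\cstar_r(G)$ is stably finite or purely infinite.
\item[(ii)] $M$ has plain paradoxes.
\end{enumerate}
\end{corollary}
\begin{proof}
$(ii)\Rightarrow(i)$: This is the ample case of \cite[Theorem~B(5)]{KMP}.

$(i)\Rightarrow(ii)$: Suppose that $(n+1)u\le nu$ but $2u\not\le u$. Then $u\neq0$ and
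$M\not\cong\NN$. Let $G$ be given by Theorem~\ref{thm:groupoid}. Over $\cstar_r(G)$ we have
$1_{n+1}\precsim1_n$, which rules out stable finiteness. We also have $1_2\not\precsim1$,
which rules out pure infiniteness.
\end{proof}

\subsection{Stably finite algebras}

A unital \cstar-algebra $A$ is \emph{separative} if $2a=a+b=2b$ implies $a=b$ in $V(A)$.

\begin{corollary}\label{cor:sf}
There is a separable, unital, simple, stably finite \cstar-algebra that is not separative and
has neither stable rank one nor strict comparison of projections. It can be chosen to have
real rank zero. Alternatively, it can be chosen to be $\cstar_r(G)$ for a minimal, principal,
ample groupoid $G$ with Cantor unit space.
\end{corollary}
\begin{proof}
Let $M_0=\NN\sqcup\{y\}$, where $y+k=2+k$ for $k\ge1$ and $y+y=4$. This monoid is simple and
conical, and $1\not\le y$. Embed it in $M$ by Theorem~\ref{thm:wehrung}, and let $u$ be the
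image of $1$. As $M$ is not cancellative, $M\not\cong\NN$. Let $A$ be either the algebra
$\cstar_r(G)$ of Theorem~\ref{thm:groupoid} or its enlargement from Theorem~\ref{thm:rr0}. In
both cases there is an order-reflecting homomorphism $M_0\to V(A)$ sending $1$ to $[1]$. Let
$[q]$ be the image of $y$.

Since $(k+1)[1]\not\le k[1]$ for all $k$ and $A$ is simple, $A$ is stably finite. We have
$2[q]=[q]+[1_2]=2[1_2]$, but $[q]\ne[1_2]$ because $1\not\precsim q$. So $A$ is not
separative. In particular $V(A)$ is not cancellative, and so $A$ does not have stable rank one
\cite[Section~6.5]{Bl}. Finally, every normalized quasitrace takes the value $2$ at $q$, yet
$1\not\precsim q$.
\end{proof}

\begin{remark}
Unital \cstar-algebras of real rank zero are exchange rings~\cite{AGOP}. So
Corollary~\ref{cor:sf} also gives a negative answer to the question, raised in~\cite{AGOP},
whether every exchange ring is separative.
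\end{remark}

\end{document}
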